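\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
\newcommand{\bM}{\mathbb M}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\capp}{\operatorname{Cap}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}

\begin{document}

\title[A local capacitary formula for the Faber-Krahn deficit]{A local capacitary formula for the Faber-Krahn deficit of the Laplacian and the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

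\begin{abstract}
We prove that the relative Faber-Krahn deficit of an open set $\Omega$ is comparable to the mean over $\Omega$ of an explicit local coefficient. This coefficient is the sum of a capacity density and the square of a local volume asymmetry. The result holds for the $p$-Laplacian for every $1<p<\infty$, in Euclidean space, on the sphere and in hyperbolic space, and requires no regularity or boundedness of $\Omega$. It replaces the capacitary lower bound of Fleschler, Tolsa and Villa for the Laplacian by a two-sided estimate.

We also prove a version of their inequality with the optimal power of the capacity and the optimal integrability. As applications, we compare the deficits for different values of $p$, and we compute the deficit in the Friedland-Hayman inequality up to dimensional constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to describe, up to constant factors, the deficit in the Faber-Krahn inequality in terms of the local geometry of the domain. Fleschler, Tolsa and Villa \cite{FTV} bounded this deficit from below by an expression involving Newtonian capacities, in response to a problem of Brasco and De Philippis \cite[Open Problem 7.23]{BD}. Their expression can be much smaller than the deficit. Our main result, Theorem \ref{thmA}, gives a capacitary square function which is comparable to it. The proof uses no linear potential theory and applies to all $p$-Laplacians.

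\subsection{Quantitative Faber-Krahn inequalities}

Let $n\geq2$ and let $\bM^n$ be $\R^n$, $\bS^n$ or $\bH^n$. Balls are geodesic balls, $|E|$ is the volume of $E$, and $\delta_B(x)$ is the distance from $x$ to $\partial B$. For $1<p<\infty$ and an open set $\Omega\subset\bM^n$ with $0<|\Omega|<\infty$, the first Dirichlet eigenvalue of the $p$-Laplacian is
$$\lambda_p(\Omega)=\inf_{0\ne u\in W_0^{1,p}(\Omega)}\frac{\int|\nabla u|^p}{\int|u|^p}.$$
(Thus $\lambda_2$ is the \emph{first} eigenvalue of the Laplacian.) Let $B_0$ be a ball with $|B_0|=|\Omega|$ and let $R$ be its radius. By the Faber-Krahn inequality, the relative deficit
$$D_p(\Omega)=1-\frac{\lambda_p(B_0)}{\lambda_p(\Omega)}$$
belongs to $[0,1)$. In the curved spaces we fix $\beta>0$ and assume that
\begin{equation}\label{eqvol}
|\Omega|\leq|\bS^n|-\beta\quad\text{if }\bM^n=\bS^n,\qquad |\Omega|\leq\beta\quad\text{if }\bM^n=\bH^n.
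\end{equation}

In $\R^n$ the deficit controls the square of the Fraenkel asymmetry. This is due to Brasco, De Philippis and Velichkov \cite{BDV} for $p=2$ and to Fusco and Zhang \cite{FZ} for general $p$. For $p=2$, Guerra, Machado and Ramos \cite{GMR} have recently found a direct proof with a computable constant. Also for $p=2$, Allen, Kriventsov and Neumayer \cite{AKN1} treated the three spaces and added the $L^2$ distance between the eigenfunctions; see \cite{AKN2} for higher eigenfunctions and resolvents.

We measure the capacity density of the complement of $\Omega$ by
$$\kappa_p(x,r)=\inf\Big\{r^{-n}\int\big(|\psi|^p+r^p|\nabla\psi|^p\big):\ \psi\in\operatorname{Lip}_c(\bM^n),\ \psi\geq1\text{ on }\bar B(x,r)\setminus\Omega\Big\}.$$
For $r\leq R$ and $K=\bar B(x,r)\setminus\Omega$, the number $\kappa_2(x,r)$ is comparable to $r^{2-n}$ times the Newtonian capacity of $K$ if $n\geq3$. If $n=2$ it is comparable to $1/\log(2r/\capp_L(K))$, where $\capp_L$ is the logarithmic capacity. In this notation the main theorem of \cite{FTV}, whose proof relies on \cite{AKN1}, reads as follows.

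\begin{theorem}[{\cite[Theorem A]{FTV}}]\label{thmFTV}
Let $a\in(0,1)$. Suppose that $|\Omega|\leq\beta$ if $\bM^n$ is $\R^n$ or $\bH^n$, and that $\beta\leq|\Omega|\leq|\bS^n|-\beta$ if $\bM^n=\bS^n$. Then
$$\lambda_2(\Omega)-\lambda_2(B_0)\geq c(n,a,\beta)\inf_{|B|=|\Omega|}\bigg(\sup_{0<s<R}\fint_{\{x\in B:\,\delta_B(x)=s\}}s\,\kappa_2(x,as)\,d\HH^{n-1}(x)\bigg)^2.$$
On the sphere, $B$ may be taken to be centered at the barycenter of $\Omega$.
\end{theorem}

The two sides are comparable for ellipsoids close to a ball, but not in general. For instance, a small hole at the center of a ball raises the eigenvalue by a multiple of its capacity, while the right-hand side only detects the square of that capacity.

To obtain a two-sided estimate we allow each point to choose its own ball. Fix $a\in(0,1)$. For a ball $B$ and $x\in B$, put
\begin{equation}\label{eqeps}
\ve_p(x,B)^2=\kappa_p\big(x,a\delta_B(x)\big)+\bigg(\frac{|(\Omega\triangle B)\cap B(x,2\delta_B(x))|}{\delta_B(x)^n}\bigg)^2,
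\end{equation}
and define
$$\ve_{p,\Omega}(x)=\inf\big\{\ve_p(x,B):\ x\in B,\ |B|=|\Omega|\big\}.$$
This function is bounded and upper semicontinuous. It is small at $x$ if, at some scale $r=\delta_B(x)$, the set $\Omega$ agrees with $B$ in $B(x,2r)$ up to small relative volume, and in $B(x,ar)$ up to small relative capacity. Our main result is the following.

\begin{theorema}\label{thmA}
Let $n\geq2$, $1<p<\infty$ and $a\in(0,1)$. For every open set $\Omega\subset\bM^n$ of finite positive volume satisfying \eqref{eqvol},
\begin{equation}\label{eqA}
C^{-1}\fint_\Omega\ve_{p,\Omega}(x)^2\,dx\ \leq\ D_p(\Omega)\ \leq\ C\fint_\Omega\ve_{p,\Omega}(x)^2\,dx.
\end{equation}
The constant $C$ depends only on $n,p,a$ and, in the curved spaces, on $\beta$.
\end{theorema}

The square function in \eqref{eqA} refers to no fixed ball and to no parametrization of $\partial\Omega$. In this respect the theorem resembles Jones' traveling salesman theorem \cite{J}. Because of the upper bound, no capacitary asymmetry can give a better lower bound for the deficit, except for the value of the constant. The restriction \eqref{eqvol} cannot be dropped in either curved space; see Section \ref{secex}.

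Our second result keeps a single ball $B$ with $|B|=|\Omega|$, as in Theorem \ref{thmFTV}. For $\xi\in\partial B$ let
$$N_B(\xi)=\sup_x\ \frac{\delta_B(x)}R\,\kappa_p\big(x,a\delta_B(x)\big)^{1/2},$$
where $x\in B$ runs over the radius ending at $\xi$. For a compact set $K$, let $\capp(K)$ be the infimum of $\int(|\nabla\psi|^2+R^{-2}\psi^2)$ over all $\psi\in\operatorname{Lip}_c(\bM^n)$ with $\psi\geq1$ on $K$.

\begin{theorema}\label{thmB}
Under the assumptions of Theorem \ref{thmA},
\begin{equation}\label{eqB0}
\inf_{|B|=|\Omega|}\frac{|\Omega\triangle B|^2}{|B|^2}\leq C\,D_p(\Omega).
\end{equation}
Let $q=\frac{2(n-1)}{n-2}$ if $n\geq3$, and let $2\leq q<\infty$ if $n=2$. Then, for every ball $B$ with $|B|=|\Omega|$,
\begin{equation}\label{eqB1}
\bigg(\fint_{\partial B}N_B^{\,q}\,d\HH^{n-1}\bigg)^{2/q}\leq C\bigg(D_p(\Omega)+\frac{|\Omega\triangle B|^2}{|B|^2}\bigg)
\end{equation}
and
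\begin{equation}\label{eqB2}
\frac1{|B|}\int_0^R s\,\capp\big(\{x\in B\setminus\Omega:\delta_B(x)\geq s\}\big)\,ds\leq C\bigg(D_2(\Omega)+\frac{|\Omega\triangle B|^2}{|B|^2}\bigg).
\end{equation}
Here $C$ may also depend on $q$.
\end{theorema}

Since $\kappa_2$ is bounded, \eqref{eqB0} and \eqref{eqB1} contain Theorem \ref{thmFTV}. This includes the assertion about the barycenter: under the hypotheses of that theorem, the ball $B'\subset\bS^n$ centered there satisfies $|\Omega\triangle B'|\leq C\inf_B|\Omega\triangle B|$, because $|\int_\Omega y-\int_By|\leq|\Omega\triangle B|$ and $|\int_By|\geq c$. Compared with Theorem \ref{thmFTV}, the supremum is now inside the integral, the capacity density is replaced by its square root, and $L^1$ is replaced by $L^q$. The last two changes are optimal, as we check in Section \ref{secex}.

The exponent $p$ enters \eqref{eqeps} only through the capacity. This has the following consequence.

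\begin{coro}\label{coro}
Let $1<p_1<p_2<\infty$ and let $\Omega$ be as in Theorem \ref{thmA}. Then $D_{p_1}(\Omega)\leq CD_{p_2}(\Omega)$, with $C=C(n,p_1,p_2,\beta)$. If
\begin{equation}\label{eqcdc}
\kappa_{p_1}(x,r)\geq c_0>0\quad\text{for all }x\notin\Omega,\ 0<r\leq R,
\end{equation}
then also $D_{p_2}(\Omega)\leq C'D_{p_1}(\Omega)$, where $C'$ depends in addition on $c_0$. In particular, the two deficits are comparable for all $\Omega$ if $p_1>n$, and for all simply connected $\Omega\subset\R^2$ if $p_1>1$.
\end{coro}

We now outline the proof of Theorem \ref{thmA}. Section \ref{secdist} relates the deficit to functions $w$ which vanish outside $\Omega$ and whose gradient is close, \emph{inside $\Omega$}, to that of the signed distance to a sphere. To construct $w$ we use the idea of \cite{GMR} of differentiating an asymmetry along level sets, and of estimating the derivative by the oscillation of the gradient and the inequality of Fusco and Julin \cite{FJ}. Our asymmetry is a truncation of the one in \cite{BDV}. In Section \ref{seclower} the value $w(x)$ selects the ball in \eqref{eqeps}, and $\ve_{p,\Omega}$ is estimated by maximal functions. In Section \ref{secupper} we go in the opposite direction: we join the balls chosen by different points into chains of increasing scale, and glue their distance functions into a test function.

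\subsection{The Friedland-Hayman inequality}

The characteristic constant of an open set $\Omega\subset\bS^n$ is the number $\alpha\geq0$ with $\alpha(\alpha+n-1)=\lambda_2(\Omega)$. Friedland and Hayman \cite{FH} proved that the constants of two disjoint sets satisfy $\alpha_1+\alpha_2\geq2$. The quantity $\min(1,\alpha_1+\alpha_2-2)$ is the coefficient in the higher dimensional form of Carleson's $\ve^2$ conjecture proposed in \cite{FTV}. Geometric lower bounds for it are given in \cite[Theorem C]{FTV}; see \cite{CET} for a recent use of eigenvalue stability and capacity in a related problem. Theorem \ref{thmA} identifies this coefficient up to constants.

\begin{theorema}\label{thmC}
Let $n\geq2$ and let $\Omega_1,\Omega_2\subset\bS^n$ be disjoint nonempty open sets. Then, with constants depending only on $n$ and $a$,
$$\min(1,\alpha_1+\alpha_2-2)\approx|\bS^n\setminus(\Omega_1\cup\Omega_2)|+\big(|\Omega_1|-|\Omega_2|\big)^2+\sum_{i=1}^2\int_{\Omega_i}\ve_{2,\Omega_i}^2.$$
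\end{theorema}

\section{Preliminaries}

\subsection{Notation and normalization}

We write $A\lesssim A'$ if $A\leq CA'$ with $C$ depending only on $n,p,a,\beta$ (and on $q$ in Section \ref{secB}), and $A\approx A'$ if also $A'\lesssim A$. The mean of $f$ over $Q$ is $f_Q$. Integrals over hypersurfaces are taken with respect to $\HH^{n-1}$.

Theorems \ref{thmA} and \ref{thmB} are unchanged if the metric is multiplied by a constant. Until the end of Section \ref{secB} we therefore \emph{rescale the metric so that $R=1$}. By \eqref{eqvol}, the curvature then lies in a fixed compact subset of $(-\infty,\pi^2)$. Fix $L\in(1,9/8]$, depending only on $n$ and $\beta$, such that the injectivity radius is at least $2L-1$. Normal coordinates on balls of radius $L$ are uniformly smooth and bi-Lipschitz, and $|B(x,r)|\approx r^n$ for $r\leq100$. The maximal operator
$$\MM f(x)=\sup_{0<r\leq10}r^{-n}\int_{B(x,r)}|f|$$
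is of weak type $(1,1)$ and bounded on $L^s$ for $s>1$, with uniform constants.

We abbreviate $D=D_p(\Omega)$, $\lambda=\lambda_p(B_0)$, $\kappa=\kappa_p$ and $\ve=\ve_{p,\Omega}$. The distance is denoted by $d$, and
$$d_z=d(z,\cdot),\qquad t_z=1-d_z,\qquad \bar d_z=\min(d_z,L).$$
Let $P(r)$ be the area of a sphere of radius $r$ and $H=P'/P$. The function $H$ is decreasing, and $\Delta d_z=H(d_z)$ in the sense of distributions. Finally, let
$$\Phi(s)=(1+s^2)^{p/2}-1.$$
This function is convex and doubling, with $\Phi(s)\approx s^2$ for $0\leq s\leq1$ and $\Phi(s)\approx s^p$ for $s\geq1$. In particular,
\begin{equation}\label{eqL1}
\int_\Omega\Phi(|f|)\lesssim\gamma\leq1\quad\Longrightarrow\quad\int_\Omega|f|\lesssim\gamma^{1/2}.
\end{equation}

\subsection{Capacities}

If $Q$ is uniformly bi-Lipschitz to a closed Euclidean ball and $f$ is Lipschitz on $Q$, then
\begin{equation}\label{eqriesz}
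|f(y)-f_Q|\lesssim\int_Q\frac{|\nabla f(\xi)|}{d(y,\xi)^{n-1}}\,d\xi\quad\text{for all }y\in Q;
\end{equation}
see the proof of \cite[Lemma 7.16]{GT}.

\begin{lemma}\label{lemcap}
Let $Q=\bar B(x,r)$ with $r\leq1$, and let $c>0$. If $f$ is Lipschitz on $Q$ and $f\geq f_Q+cr$ on $Q\setminus\Omega$, then
$$\kappa(x,r)\lesssim_c r^{-n}\int_Q\Phi(|\nabla f|).$$
\end{lemma}

\begin{proof}
Using normal coordinates and scaling, we may take $Q$ to be the Euclidean unit ball. Let $h=|\nabla f|\,\one_{Q\cap\{|\nabla f|>c'\}}$. If $c'$ is a small multiple of $c$, then \eqref{eqriesz} shows that the continuous function $h*|\cdot|^{1-n}$ is $\gtrsim c$ on $Q\setminus\Omega$. By the Calder\'on-Zygmund theorem its norm in $W^{1,p}(B(0,L))$ is $\lesssim\|h\|_p$. Multiplying it by a cutoff and a constant, and mollifying, we get $\kappa\lesssim_c\int h^p\lesssim_c\int_Q\Phi(|\nabla f|)$.
\end{proof}

We will also use the following truncation. If $\psi_0$ is admissible in the definition of $\kappa(x,r)$, then $\psi=\min(1,(4\psi_0-1)_+)$ equals $1$ in a neighborhood of $\bar B(x,r)\setminus\Omega$, and
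\begin{equation}\label{eqtrunc}
|\{\psi>0\}|+r^p\int|\nabla\psi|^p\lesssim\int\big(|\psi_0|^p+r^p|\nabla\psi_0|^p\big).
\end{equation}

\subsection{Comparison of two unit balls}

The function $d(x,z)$ is uniformly smooth on $\{1/8\leq d\leq L\}$. Hence, wherever the left-hand side is defined,
\begin{equation}\label{eqgrad}
|\nabla t_z-\nabla t_{z'}|\lesssim\min(1,d(z,z'))\quad\text{in }\{1/4\leq d_z\leq(1+L)/2\}.
\end{equation}

\begin{lemma}\label{lemballs}
There is $\epsilon_0>0$ such that the following holds. Let $\xi\in\partial B(z,1)$, $0<r\leq1$, $\epsilon\leq\epsilon_0$, and suppose that $|(B(z,1)\triangle B(z',1))\cap B(\xi,r)|\leq\epsilon r^n$. Then $d(z,z')\lesssim\epsilon$, and $|t_z-t_{z'}|\lesssim\epsilon r$ in $B(\xi,5r)$.
\end{lemma}

\begin{proof}
It suffices to prove that $d(z,z')+|t_{z'}(\xi)|/r\lesssim\epsilon$. The last assertion then follows from \eqref{eqgrad} if $r$ is small, and from $|t_z-t_{z'}|\leq d(z,z')$ otherwise. We choose small constants $\sigma_0$, $r_0$, $\epsilon_0$ in this order. Shrinking $r$ by a fixed factor, we may assume that $r\leq r_0$.

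The sphere $\partial B(z',1)$ meets $B(\xi,r/2)$, since otherwise the symmetric difference would have measure $\gtrsim r^n$ in that ball. Put
$$\nu=\nabla t_z(\xi),\qquad\nu'=\nabla t_{z'}(\xi),\qquad\mu=t_{z'}(\xi)/r\in[-\tfrac12,\tfrac12],\qquad\sigma=|\mu|+|\nu'-\nu|.$$
Since $z=\exp_\xi\nu$ and $z'=\exp_\xi((1-\mu r)\nu')$, we have $d(z,z')\lesssim\sigma$. So the Hessian of $t_{z'}-t_z$ is $O(\sigma)$ in $B(\xi,r)$. For $|y|<1$ let $F_0(y)=t_z(\exp_\xi ry)/r$ and $F_1(y)=t_{z'}(\exp_\xi ry)/r$. In the $C^1$ norm,
$$F_0(y)=\nu\cdot y+O(r),\qquad F_1(y)-F_0(y)=\ell(y)+O(r\sigma),\qquad\ell(y):=\mu+(\nu'-\nu)\cdot y.$$
By assumption, $F_0$ and $F_1$ have different signs on a set of measure $\lesssim\epsilon$.

If $\sigma\geq\sigma_0$, the half-spaces $\{\nu\cdot y>0\}$ and $\{\mu+\nu'\cdot y>0\}$ differ in the unit ball by a measure at least $c(\sigma_0)$. This is impossible for small $r_0$ and $\epsilon_0$. So $\sigma<\sigma_0$. Then the zero sets of $F_0$ and $F_1$ are graphs over the disc $\{y\perp\nu:|y|<1/2\}$, and their vertical distance over $y$ is at least $c|\ell(y)|-Cr\sigma$. Since $(\nu'-\nu)\cdot\nu=O(\sigma^2)$, the mean of $|\ell|$ over the disc is $\gtrsim\sigma$. Hence $\sigma\lesssim\epsilon$.
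\end{proof}

\subsection{The isoperimetric deficit}

In this subsection $E$ is a bounded open set with smooth boundary and outer unit normal $\nu$, whose volume is that of a ball of radius $\rho\in[1/4,1]$. Put $I(E)=\HH^{n-1}(\partial E)-P(\rho)$. In our normalization, the quantitative isoperimetric inequalities of \cite{FMP} in $\R^n$, of \cite{BDF} in $\bS^n$ and of \cite{BDS} in $\bH^n$ give the following.

\begin{theorem}\label{thmiso}
There is a point $z$ such that $|E\triangle B(z,\rho)|^2\lesssim I(E)$.
\end{theorem}

For an arbitrary point $z$ we define
\begin{align*}
A_z(E)&=\int_E\bar d_z-\int_{B(z,\rho)}\bar d_z=\int_{E\triangle B(z,\rho)}|\bar d_z-\rho|,\\
O_z(E)&=\int_{\partial E}\big(|\nu-\nabla d_z|^2+(\bar d_z-\rho)^2\big)+\Big|\int_{\partial E}(\bar d_z-\rho)\Big|.
\end{align*}
Since $|\{|\bar d_z-\rho|<h\}|\lesssim h$ for $h\leq L-1$, we have, even without smoothness of $E$,
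\begin{equation}\label{eqAm}
|E\triangle B(z,\rho)|^2\lesssim A_z(E).
\end{equation}
The next lemma is a form of the Fusco-Julin inequality \cite{FJ}. We include a proof because we need it for a prescribed center and in all three spaces.

\begin{lemma}\label{lemiso}
We have $O_z(E)\lesssim I(E)+A_z(E)$ and $A_z(E)\lesssim I(E)+|E\triangle B(z,\rho)|^2$.
\end{lemma}

\begin{proof}
We omit $E$ and $z$ from the notation $I,A,O$. Let $X=\chi(d_z)\nabla d_z$, where $\chi\in C_c^\infty((0,L))$, $0\leq\chi\leq1$, and $\chi=1$ on $[1/4,1]$. For $j=0,1,2$, the divergence of $(\bar d_z-\rho)^jX$ is a Lipschitz function of $\bar d_z$. As $E$ and $B(z,\rho)$ have the same volume, its integrals over these two sets differ by at most $CA$. The divergence theorem gives
$$\int_{\partial E}(1-X\cdot\nu)\leq I+CA,\qquad\Big|\int_{\partial E}(\bar d_z-\rho)^jX\cdot\nu\Big|\lesssim A\quad(j=1,2).$$
Since $|\nu-\nabla d_z|^2\leq4(1-X\cdot\nu)$ and $|\bar d_z-\rho|\leq1$, the first estimate follows.

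Let $F=E\triangle B(z,\rho)$, $h_0=L-1$, and let $K$ be a large constant. If $K|F|\geq h_0$, then $A\leq|F|\lesssim K|F|^2$. Otherwise, consider the shells
$$\Sigma=\{h/2<\pm(d_z-\rho)<h\},\qquad h=2^{-j}h_0\geq K|F|,\quad j\geq0.$$
Stretching the radial variable by $1/h$ identifies $\Sigma$ with $(1/2,1)\times\bS^{n-1}$, and turns $F\cap\Sigma$ into a set of measure $\approx|F\cap\Sigma|/h\leq1/K$. By the relative isoperimetric inequality in this cylinder,
$$h\,|F\cap\Sigma|\lesssim K^{-1/n}\int_{\partial E\cap\Sigma}\big(h\,|\nu_{\rm tan}|+h^2\big)\lesssim K^{-1/n}\int_{\partial E\cap\Sigma}\big(|\nu-\nabla d_z|^2+(\bar d_z-\rho)^2\big),$$
where $\nu_{\rm tan}$ is the component of $\nu$ orthogonal to $\nabla d_z$. In each of the two regions $\Sigma=\{\pm(d_z-\rho)>h_0\}$, the relative isoperimetric inequality for small volumes gives
$$|F\cap\Sigma|\lesssim K^{-1/n}\HH^{n-1}(\partial E\cap\Sigma)\lesssim K^{-1/n}\int_{\partial E\cap\Sigma}(\bar d_z-\rho)^2.$$
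Almost everywhere in the rest of the space, $|\bar d_z-\rho|\leq K|F|$. Therefore
$$A\leq K|F|^2+CK^{-1/n}O\leq K|F|^2+C'K^{-1/n}(I+A),$$
and we conclude by taking $K$ large.
\end{proof}

\subsection{The eigenfunction of the ball}

Let $U(d_z)$ be the first eigenfunction of $B(z,1)$, with $U(0)=1$. Then $U\in C^1([0,1])$ is decreasing, $U(1)=0$, and
$$P(r)\,|U'(r)|^{p-1}=\lambda\int_0^rP\,U^{p-1}.$$
Since $\lambda\approx1$, this gives $|U'|\lesssim1$, and then $|U'|\approx1$ on $[1/4,1]$ and $U(r)\approx1-r$ on $[0,1]$. Put $m=-U'/U$. Direct differentiation yields
\begin{equation}\label{eqode}
(P\,m^{p-1})'=\big(\lambda+(p-1)m^p\big)P,\qquad\big((p-1)|U'|^p+\lambda U^p\big)'=-pH\,|U'|^p.
\end{equation}

\section{The deficit and approximate distance functions}\label{secdist}

\begin{mlemma}\label{main}
Let $\gamma>D$.
\begin{enumerate}
\item[(a)] There is a point $z_0$ with $|\Omega\triangle B(z_0,1)|^2\lesssim\gamma$.
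\item[(b)] If $B=B(z,1)$ and $|\Omega\triangle B|^2\leq\gamma$, there is a Lipschitz function $w:\bM^n\to[0,1]$ with compact support in $\Omega$ such that
\begin{equation}\label{eqmain}
\int_\Omega\Phi(|\nabla w-\nabla t_z|)+\int_{\Omega\cup B}\min(1,|w-t_z|^2)\lesssim\gamma.
\end{equation}
\end{enumerate}
\end{mlemma}

We may assume that $\gamma$ is small, since otherwise any $z_0$ and $w=0$ will do. We first construct a function which almost solves the eikonal equation and has almost isoperimetric level sets.

\begin{lemma}\label{lemlevel}
There are $\tau>0$ and a Lipschitz function $w_0:\bM^n\to[0,\tau]$, with compact support in $\Omega$, with the following properties. Put $S=\{0<w_0<\tau\}$ and $E_s=\{w_0>s\}$, and let $\rho(s)$ be the radius of a ball of volume $|E_s|$. Then $w_0$ is $C^1$ in $S$ with finitely many critical points, $\partial E_s$ is smooth for a.e.\ $s\in(0,\tau)$, and
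\begin{gather}
\int_S\Phi\big(\big||\nabla w_0|-1\big|\big)+\int_0^\tau I(E_s)\,ds\lesssim\gamma,\label{eqw0}\\
1-\rho(0)\lesssim\gamma,\qquad\rho(\tau^-)=\tfrac14,\qquad|\rho(s)-(1-s)|\lesssim\gamma^{1/2}\quad(0\leq s<\tau).\label{eqrho}
\end{gather}
\end{lemma}

\begin{proof}
We have $\lambda_p(\Omega)<(1+2\gamma)\lambda$. So there is $u\geq0$ with compact support in $\Omega$ such that $\int u^p=1$ and $\int|\nabla u|^p\leq(1+2\gamma)\lambda$. We may take $u$ to be the positive part of a Morse function: approximate a smooth test function uniformly in $C^1$ by a Morse function, subtract a small constant, and normalize the positive part.

Let $r(h)$ be the radius of a ball of volume $|\{u>h\}|$. It decreases continuously and strictly from $r(0)<1$ to $r(\max u)=0$. Its inverse $u^*$, extended by zero, is the profile of the symmetric decreasing rearrangement of $u$. Put
$$b(h)=h\,m(r(h)),\qquad\Psi(s)=s^p-1-p(s-1)\approx\Phi(|s-1|)\quad(s\geq0).$$
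By \eqref{eqode}, Fubini's theorem and equimeasurability,
$$p\int_0^{\max u}b(h)^{p-1}P(r(h))\,dh=\int_0^{r(0)}(u^*)^p\big(\lambda+(p-1)m^p\big)P\,dr=\lambda+(p-1)\int b(u)^p.$$
Together with the coarea formula, this gives
\begin{equation}\label{eqid}
\int_{\{u>0\}}b(u)^p\,\Psi\Big(\frac{|\nabla u|}{b(u)}\Big)+p\int_0^{\max u}b(h)^{p-1}I(\{u>h\})\,dh=\int|\nabla u|^p-\lambda\lesssim\gamma.
\end{equation}
The rearrangement of $u$ is Lipschitz and its energy is at most that of $u$ (see \cite{Ba}), and the same identity applies to it. In terms of $f=u^*/U$ and $\omega=|f'|/(fm)$, we obtain
\begin{equation}\label{eqrad}
\int_0^{r(0)}f^p\,|U'|^p\,\Phi(\omega)\,P\,dr\lesssim\gamma.
\end{equation}

We claim that $u^*(1/4)\approx1$. The upper bound is Chebyshev's inequality. A ball of radius $1/4$ has eigenvalue at least $(1+c)\lambda$, by strict monotonicity and compactness of the range of curvatures. So the radial function $(u^*-u^*(1/4))_+$ has $L^p$ norm at most $1-c'$, and the lower bound follows.

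Thus $f(1/4)\approx1$, while $f(r(0))=0$. Let $r_1\in(1/4,r(0))$ be the first point where $|\log(f/f(1/4))|=1$. On $[1/4,r_1]$ we have $f\approx1$ and $m(r)\approx(1-r)^{-1}$. We use \eqref{eqrad}, together with the Cauchy-Schwarz inequality on $\{\omega\leq1\}$ and the bound $\omega\lesssim\Phi(\omega)$ on $\{\omega>1\}$. This yields
$$1\leq\int_{1/4}^{r_1}\omega\,m\,dr\lesssim\Big(\frac\gamma{1-r_1}\Big)^{1/2}+\frac\gamma{1-r_1},$$
so $1-r_1\lesssim\gamma$.

Let $h_1=u^*(r_1)$ and $h_2=u^*(1/4)$. Since $b(u^*)=f|U'|$, the continuous function $b$ is comparable to $1$ on $[h_1,h_2]$. Define
$$w_0(x)=\int_{h_1}^{h_2}\frac{\one_{\{u(x)>h\}}}{b(h)}\,dh,\qquad\tau=\int_{h_1}^{h_2}\frac{dh}{b(h)}.$$
Then \eqref{eqw0} follows from \eqref{eqid}, and $\rho(0)=r_1$, $\rho(\tau^-)=1/4$. As $\nabla w_0\ne0$ a.e.\ in $S$, the coarea formula shows that $\rho$ is absolutely continuous and
\begin{equation}\label{eqrhoprime}
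-P(\rho(s))\,\rho'(s)=\int_{\partial E_s}|\nabla w_0|^{-1}.
\end{equation}
Hence, by \eqref{eqw0} and \eqref{eqL1},
$$\int_0^\tau|\rho'+1|\,ds\lesssim\int_0^\tau I(E_s)\,ds+\int_S\big||\nabla w_0|-1\big|\lesssim\gamma^{1/2},$$
which completes the proof of \eqref{eqrho}.
\end{proof}

\begin{proof}[Proof of Main Lemma \ref{main}]
Write $\sigma=|\nabla w_0|$ and
$$J(s)=I(E_s)+\int_{\partial E_s}\frac{\Phi(|\sigma-1|)}\sigma,\qquad\text{so that}\quad\int_0^\tau J\lesssim\gamma.$$
For any point $z$, the function $A(s)=A_z(E_s)$ is absolutely continuous on $[0,\tau)$. By the coarea formula and \eqref{eqrhoprime},
$$A'(s)=-\int_{\partial E_s}\frac{\bar d_z-\rho(s)}\sigma.$$
On $\partial E_s$ we have $\nabla w_0=-\sigma\nu$. Writing $y=\bar d_z-\rho(s)\in[-1,1]$, we claim that
$$|y|\,\Big|\frac1\sigma-1\Big|+\frac{y^2+\Phi(|\nabla w_0-\nabla t_z|)}\sigma\lesssim y^2+|\nu-\nabla d_z|^2+\frac{\Phi(|\sigma-1|)}\sigma.$$
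If $|\sigma-1|\leq1/2$ this follows from the triangle and Young inequalities. If $|\sigma-1|>1/2$, the last term alone dominates the left-hand side. Integrating over $\partial E_s$ and using Lemma \ref{lemiso}, we get
\begin{equation}\label{eqgron}
|A'(s)|+\int_{\partial E_s}\frac{(\bar d_z-\rho(s))^2+\Phi(|\nabla w_0-\nabla t_z|)}\sigma\lesssim O_z(E_s)+J(s)\lesssim A(s)+J(s).
\end{equation}

By \eqref{eqrho}, $\tau=3/4+O(\gamma^{1/2})$. So there is a regular value $s_0$ with $I(E_{s_0})\lesssim\gamma$. Let $z_0$ be the point given by Theorem \ref{thmiso} for $E_{s_0}$. If $d(z,z_0)\lesssim\gamma^{1/2}$, then $A_z(E_{s_0})\lesssim\gamma$ by Lemma \ref{lemiso}. Gronwall's inequality and \eqref{eqgron} then give
\begin{equation}\label{eqsupA}
\sup_{0\leq s<\tau}A_z(E_s)\lesssim\gamma.
\end{equation}
We have $E_0\subset\Omega$ and $|\Omega\setminus E_0|\lesssim1-\rho(0)\lesssim\gamma$. Thus (a) follows from \eqref{eqAm} and \eqref{eqsupA} with $z=z_0$ and $s=0$.

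Now let $z$ be as in (b) and write $t=t_z$. By (a) and Lemma \ref{lemballs} with $r=1$, we have $d(z,z_0)\lesssim\gamma^{1/2}$. So \eqref{eqsupA} holds. Integrating \eqref{eqgron} in $s$ and using \eqref{eqrho},
\begin{equation}\label{eqS}
\int_S\Big(\Phi(|\nabla w_0-\nabla t|)+\min(1,|w_0-t|^2)\Big)\lesssim\gamma.
\end{equation}
Here we used that $\min(1,|w_0-t|)\lesssim|w_0-(1-\bar d_z)|$, as $w_0\geq0$.

It remains to modify $w_0$ near $z$. Take a smooth $\zeta$ with values in $[0,1]$ and $|\nabla\zeta|\lesssim1$, equal to $0$ on $B(z,1/3)$ and to $1$ outside $B(z,1/2)$. Set
$$w=\zeta w_0+(1-\zeta)\,t\,\min(1,4w_0),$$
$$Z=(\Omega\setminus E_0)\cup\big(B(z,\tfrac12)\setminus E_{1/4}\big)\cup\big(\{w_0=\tau\}\setminus B(z,\tfrac13)\big).$$
By \eqref{eqrho} and \eqref{eqsupA}, applied with $s=1/4$ and with $s\to\tau$, we have $|Z|\lesssim\gamma$. Since $|\nabla w|\lesssim1+\sigma$, the contribution of $Z$ to \eqref{eqmain} is $\lesssim|Z|+\int_S\Phi(|\sigma-1|)\lesssim\gamma$. On $\Omega\setminus Z$ we have $w-t=\zeta(w_0-t)$, and the points of $\Omega\setminus Z$ outside $B(z,1/3)$ belong to $S$. So the contribution of $\Omega\setminus Z$ is controlled by \eqref{eqS}. Finally,
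$$\int_{B\setminus\Omega}|w-t|^2\leq\int_{B\setminus E_0}t\lesssim A_z(E_0)+1-\rho(0)\lesssim\gamma.\qedhere$$
\end{proof}

The converse of the Main Lemma is proved by a calibration argument.

\begin{lemma}\label{lemconv}
For every point $z$ and every $w\in W_0^{1,p}(\Omega)$ with $0\leq w\leq1$,
$$D\lesssim\mathcal E:=\int_\Omega\Phi(|\nabla w-\nabla t_z|).$$
\end{lemma}

\begin{proof}
We may assume that $\mathcal E$ is small. Let $\rho=1-w$, $u=U(\rho)\in W_0^{1,p}(\Omega)$, and $W(s)=\int_s^1|U'|^p$. Since $|\nabla t_z|=1$, Taylor's formula gives
$$|\nabla w|^p\leq p\,\nabla w\cdot\nabla t_z-(p-1)+C\,\Phi(|\nabla w-\nabla t_z|).$$
We multiply by $|U'(\rho)|^p$, note that $|U'(\rho)|^p\nabla w=\nabla(W(\rho))$, and integrate by parts. This is allowed because $W(\rho)$ is a bounded function in $W_0^{1,p}(\Omega)$ and $\|H(d_z)\|_{L^{3/2}(\Omega)}\lesssim1$. We obtain
\begin{equation}\label{eqcal}
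\int_\Omega\big(|\nabla u|^p-\lambda u^p\big)\leq\int_\Omega F(\rho,d_z)+C\mathcal E,
\end{equation}
where $F(s,r)=pW(s)H(r)-(p-1)|U'(s)|^p-\lambda U(s)^p$. By \eqref{eqode},
$$\partial_sF(s,r)=p\,|U'(s)|^p\,\big(H(s)-H(r)\big).$$
Since $H$ is decreasing, $F_0(r):=\max_{0\leq s\leq1}F(s,r)$ is attained at $s=\min(r,1)$, and $F_0$ is nonincreasing. Hence
$$\int_\Omega F(\rho,d_z)\leq\int_\Omega F_0(d_z)\leq\int_{B(z,1)}F(d_z,d_z)=0.$$
The last equality holds because \eqref{eqcal} is an identity, with left-hand side zero, when $\Omega=B(z,1)$ and $w=(t_z)_+$. Thus $(\lambda_p(\Omega)-\lambda)\int u^p\lesssim\mathcal E$.

Finally, by \eqref{eqL1},
$$\|w\|_3\gtrsim\int_\Omega w\,H(d_z)=\int_\Omega\nabla w\cdot\nabla t_z\geq|\Omega|-C\mathcal E^{1/2}\gtrsim1.$$
As $0\leq w\leq1$, $|\Omega|\approx1$ and $u\approx w$, this implies $\int u^p\gtrsim1$.
\end{proof}

\section{Proof of the lower bound in Theorem \ref{thmA}}\label{seclower}

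Let $\gamma>D$. We have to show that $\int_\Omega\ve^2\lesssim\gamma$. Since $\ve\lesssim1$, we may assume that $\gamma$ is small. By the Main Lemma (with $C\gamma$ in part (b)), there are $B=B(z,1)$ with $|\Omega\triangle B|^2\lesssim\gamma$ and $w$ satisfying \eqref{eqmain}. Put
$$t=t_z,\qquad g=|\nabla w-\nabla t|\,\one_\Omega.$$
Applying the maximal theorem in $L^2$ to $g\one_{\{g\leq1\}}$ and in $L^{\min(p,2)}$ to $g\one_{\{g>1\}}$, we get
\begin{equation}\label{eqMg}
\int\min(1,\MM g)^2\lesssim\int\Phi(g)\lesssim\gamma.
\end{equation}
Let $r_0$ and $\eta$ be small constants, independent of $\gamma$.

\subsection{Points deep inside $B$}

Suppose that $t(x)\geq r_0$. Let $Q=\bar B(x,at(x))$ and $f=\min(|t-w|,(1-a)r_0)$. On $Q\setminus\Omega$ we have $f=(1-a)r_0$, so $|\nabla f|\leq g$ a.e.\ in $Q$. Also $f_Q\lesssim\gamma^{1/2}$, by \eqref{eqmain}. Lemma \ref{lemcap} gives $\kappa(x,at(x))\lesssim\gamma$. Therefore
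\begin{equation}\label{eqdeep}
\ve(x)^2\leq\ve_p(x,B)^2\lesssim\gamma\quad\text{if }t(x)\geq r_0.
\end{equation}

\subsection{Points close to $\partial B$}

Let
$$G=\big\{x\in\Omega:\ t(x)<r_0,\ \ w(x)>0,\ \ |w(x)-t(x)|\leq r_0,\ \ \MM g(x)\leq\eta\big\}.$$
Since $g=1$ a.e.\ on $\Omega\cap\{w=0\}$, it follows from \eqref{eqmain} and \eqref{eqMg} that
\begin{equation}\label{eqbad}
|\Omega\cap\{t<r_0\}\setminus G|\lesssim\gamma.
\end{equation}

\begin{lemma}\label{lemlocal}
Let $c=(1-a)/4$. For every $x\in G$,
\begin{equation}\label{eqpoint}
\ve(x)^2\lesssim\MM g(x)^2+|w(x)-t(x)|^2+w(x)^{-n}\int_{B(x,aw(x))}\Phi(g).
\end{equation}
Moreover, if $x,y\in G$ and $B(x,aw(x))$ meets $B(y,aw(y))$, then $w(y)>c\,w(x)$.
\end{lemma}

\begin{proof}
We use polar coordinates $(t,\theta)$ centered at $z$, with $\theta\in\bS^{n-1}$. Write $x=(t_0,\theta_0)$, $r=w(x)$ and $v=t_0-r$. Then $r\leq2r_0$ and $|t_0|,|v|\leq r_0$. Let $\Delta\subset\bS^{n-1}$ be a closed cap centered at $\theta_0$, of radius $\approx r$, such that
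$$B(x,2r)\subset\CC:=[t_0-2r,t_0+2r]\times\Delta.$$
We take $r_0$ so small that $\CC$ lies in the region of \eqref{eqgrad}. The set $\CC^+=\CC\cap\{t\geq v+2cr\}$ contains $\bar B(x,(a+c)r)$ and is uniformly bi-Lipschitz to a ball of radius $r$. On $\CC^+$ define
$$f=\min(|t-v-w|,cr).$$
Then $f(x)=0$, and $f=cr$ at all points of $\CC^+$ where $w\leq cr$. In particular $f=cr$ on $\CC^+\setminus\Omega$, so $|\nabla f|\leq g$ a.e.\ in $\CC^+$. By \eqref{eqriesz},
\begin{equation}\label{eqf}
f_{\CC^+}\lesssim r\,\MM g(x),\qquad f(y)\lesssim r\big(\MM g(x)+\MM g(y)\big)\quad\text{for }y\in\CC^+.
\end{equation}

Suppose that $y$ is as in the last assertion and $w(y)\leq cr$. Then $d(x,y)\leq(a+c)r$, so $y\in\CC^+$ and $f(y)=cr$. For small $\eta$ this contradicts \eqref{eqf}, and the last assertion follows. For small $\eta$, \eqref{eqf} also shows that the mean of $f$ over $\bar B(x,ar)$ is at most $cr/2$. By Lemma \ref{lemcap},
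\begin{equation}\label{eqkap}
\kappa(x,ar)\lesssim r^{-n}\int_{B(x,ar)}\Phi(g).
\end{equation}

Next we show that
\begin{equation}\label{eqflat}
|(\Omega\triangle\{t>v\})\cap\CC|\lesssim r^n\,\MM g(x).
\end{equation}
For $\theta\in\Delta$ put
$$e(\theta)=f(t_0+2r,\theta)+\int_{t_0-2r}^{t_0+2r}g(t,\theta)\,dt.$$
For a.e.\ $\theta$, the first term is at most $\fint_{t_0}^{t_0+2r}f\,dt+\int_{t_0}^{t_0+2r}g\,dt$. So $\int_\Delta e\lesssim r^n\MM g(x)$, by \eqref{eqf}. It is therefore enough to show that, for a.e.\ $\theta$, the set in \eqref{eqflat} meets the ray of direction $\theta$ in a set of length $\lesssim e(\theta)$. We omit $\theta$ from the notation.

If $e\geq cr$ there is nothing to prove. Otherwise $f(t_0+2r)=|3r-w(t_0+2r)|<cr$, so $w(t_0+2r)>0$. Let $(t_1,t_0+2r]$ be the largest interval of this form, with $t_1\geq t_0-2r$, on which $w>0$. This interval lies in $\Omega$, so $|\partial_tw-1|\leq g$ on it. Hence
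$$|w(t_1)-(t_1-v)|\leq e.$$
Since $w(t_1)\geq0$, we get $t_1\geq v-e>t_0-2r$. Thus $w(t_1)=0$ and $|t_1-v|\leq e$. Also, $\one_\Omega\leq\partial_tw+g$ a.e., so
$$\int_{t_0-2r}^{t_1}\one_\Omega\,dt\leq w(t_1)-w(t_0-2r)+e\leq e.$$
The length in question is at most $2e$, and \eqref{eqflat} follows.

Finally, let $z'=\exp_x((1-r)\nabla t(x))$ and $B'=B(z',1)$. Then $x\in B'$, $\delta_{B'}(x)=r$ and $d(z,z')\leq|v|$. The function $t_{z'}-(t-v)$ vanishes at $x$, so by \eqref{eqgrad} it is $O(|v|r)$ in $B(x,2r)$. Consequently
$$|(B'\triangle\{t>v\})\cap B(x,2r)|\lesssim|v|\,r^n.$$
Together with \eqref{eqkap} and \eqref{eqflat}, this bounds $\ve_p(x,B')^2$ by the right-hand side of \eqref{eqpoint}.
\end{proof}

Fix a point $\xi$. By the last assertion of the lemma, all points of $G_\xi=\{x\in G:d(x,\xi)<aw(x)\}$ have comparable values of $w$. So $\int_{G_\xi}w^{-n}\lesssim1$. Integrating \eqref{eqpoint} and using Fubini's theorem, \eqref{eqmain} and \eqref{eqMg}, we find that $\int_G\ve^2\lesssim\gamma$. With \eqref{eqdeep} and \eqref{eqbad}, this proves the first inequality in \eqref{eqA}.\qed

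\section{Proof of the upper bound in Theorem \ref{thmA}}\label{secupper}

Let $e=\ve+\epsilon$, where $\epsilon>0$ is arbitrary, and let $\Gamma=\int_\Omega e^2$. We will construct $z$ and $w$ as in Lemma \ref{lemconv} with $\mathcal E\lesssim\Gamma$. Letting $\epsilon\to0$ then finishes the proof. We put $b=10^{-4}a$, and we choose a small constant $\theta$ and then a much smaller constant $\eta$.

\subsection{A covering of Whitney type}

For each $y\in\Omega$ choose a unit ball $B_y\ni y$ with $\ve_p(y,B_y)<e(y)$, and let $r_y=\delta_{B_y}(y)$. The radii $r_y$ of nearby points may be very different, so we compare them with a more stable scale. For $x\in\Omega$ let
$$\ell(x)=\max\{r\in(0,1]:\ |B(x,r)\setminus\Omega|\leq\theta r^n\}.$$
The set $B(y,1.1r_y)\setminus B_y$ contains a ball of radius $\approx r_y$. So there is $c_1>0$, independent of $\theta$ and of small $\eta$, such that
\begin{equation}\label{eqgood}
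|B(y,r_y)\setminus\Omega|\leq\eta r_y^n,\qquad|B(y,1.1r_y)\setminus\Omega|\geq c_1(1.1r_y)^n\qquad\text{if }e(y)\leq\eta.
\end{equation}
Taking $\eta\leq2^{-n}\theta$, the first inequality implies that
\begin{equation}\label{eqell}
\ell(x)\geq r_y-d(x,y)\qquad\text{if }e(y)\leq\eta\text{ and }d(x,y)\leq r_y/2.
\end{equation}

By Vitali's lemma there are disjoint balls $Q_i=B(x_i,b\ell_i)$, with $x_i\in\Omega$ and $\ell_i=\ell(x_i)$, such that the balls $5Q_i$ cover $\Omega$. Let
$$T_i=\big\{y\in Q_i\cap\Omega:\ \MM\one_{B(x_i,\ell_i)\setminus\Omega}(y)<c_1\big\}.$$
For small $\theta$, the weak type inequality gives $|T_i|\geq|Q_i|/2$. Choose $y_i\in T_i$ such that $e_i:=e(y_i)$ satisfies $e_i^2\leq\fint_{T_i}e^2$. Then
\begin{equation}\label{eqsum}
\sum_i\ell_i^n\lesssim1,\qquad\sum_ie_i^2\,\ell_i^n\lesssim\Gamma.
\end{equation}
Write $B_i=B_{y_i}=B(z_i,1)$, $r_i=r_{y_i}$ and $t_i=t_{z_i}$. We call $i$ \emph{good} if $e_i\leq\eta$, and \emph{bad} otherwise.

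If $i$ is good, \eqref{eqgood} and the definition of $T_i$ show that $B(y_i,1.1r_i)\not\subset B(x_i,\ell_i)$. So $1.1r_i\geq(1-b)\ell_i$. Then \eqref{eqell} applies to $x_i$ and $y_i$, and we get
\begin{equation}\label{eqrl}
r_i\geq0.9\,\ell_i,\qquad\ell_i\geq0.9\,r_i,\qquad10Q_i\subset B(y_i,ar_i/10).
\end{equation}
We say that $j$ is a \emph{neighbor} of a good index $i$ if $10Q_j$ meets $B(y_i,r_i/10)$.

\begin{lemma}\label{lemneigh}
Let $j$ be a neighbor of a good index $i$. Then $\ell_j\geq0.89\,r_i$. If $j$ is also good, then $0.8\leq r_j/r_i\leq1.25$, $d(y_i,y_j)\leq0.11\,r_i$, and
$$d(z_i,z_j)\lesssim e_i+e_j,\qquad|t_i-t_j|\lesssim(e_i+e_j)\,r_i\quad\text{in }B(y_i,r_i).$$
\end{lemma}

\begin{proof}
If $\ell_j\leq r_i$, then $d(x_j,y_i)\leq0.11r_i$, and \eqref{eqell} gives $\ell_j\geq0.89r_i$. This proves the first claim.

Let $j$ be good. By \eqref{eqrl}, $r_j\geq0.8r_i$. If $r_j\geq r_i$, then $d(x_i,y_j)\leq b\ell_i+r_i/10+11b\ell_j\leq0.11r_j$. So $\ell_i\geq0.89r_j$ by \eqref{eqell}, and $r_i\geq0.8r_j$. It follows that $d(y_i,y_j)\leq r_i/10+11b\ell_j\leq0.11r_i$.

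Take $\xi\in\partial B_i$ with $d(\xi,y_i)=r_i$. The ball $B(\xi,0.4r_i)$ lies in both $B(y_i,2r_i)$ and $B(y_j,2r_j)$. So $|(B_i\triangle B_j)\cap B(\xi,0.4r_i)|\lesssim(e_i+e_j)r_i^n$, and Lemma \ref{lemballs} applies.
\end{proof}

If $i$ and $j$ are good and $10Q_i$ meets $10Q_j$, then they are neighbors and their radii are comparable. Hence each good $10Q_i$ meets a bounded number of good $10Q_j$.

\subsection{The choice of the center}

We call a good index $i$ a \emph{top} if $r_i\geq2/3$. In that case $B_i\subset B(y_i,2r_i)$. Since $|B_i|=|\Omega|$, we get $|\Omega\triangle B_i|=2|B_i\setminus\Omega|\leq2e_i$. By \eqref{eqsum} there are finitely many tops. Let $z$ be the center $z_i$ of a top with the smallest $e_i$, or any point if there are no tops. By Lemma \ref{lemballs} with $r=1$,
\begin{equation}\label{eqtop}
d(z_i,z)\lesssim e_i\quad\text{for every top }i.
\end{equation}

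\begin{lemma}\label{lemchain}
The function $h=\sum_je_j\one_{B(x_j,3\ell_j)}$ satisfies $\int h^2\lesssim\Gamma$. For every good $i$,
$$\min(1,d(z_i,z))\lesssim h\quad\text{in }10Q_i.$$
\end{lemma}

\begin{proof}
The first claim follows from a duality argument of Boman \cite{Bo}. For $\varphi\geq0$, by \eqref{eqsum} and the disjointness of the $Q_j$,
$$\int h\varphi\lesssim\sum_je_j\ell_j^n\inf_{Q_j}\MM\varphi\lesssim\int\Big(\sum_je_j\one_{Q_j}\Big)\MM\varphi\lesssim\Gamma^{1/2}\|\varphi\|_2.$$

Let $i$ be good and not a top. Let $y^+$ be the point of the geodesic from $y_i$ to $z_i$ at distance $0.09r_i$ from $y_i$, so that $t_i(y^+)=1.09r_i$. By \eqref{eqgood}, $B(y^+,r_i/100)$ meets $\Omega$, and hence some $5Q_j$. We choose one such $j$ and call it the parent of $i$. It is a neighbor of $i$. If $j$ is good, then $d(y_j,y^+)\leq0.02r_i$, and Lemma \ref{lemneigh} gives
$$r_j=t_j(y_j)\geq1.07r_i-C\eta r_i\geq1.05r_i.$$

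Starting from any good $i=i_0$ and taking parents, we therefore obtain a finite chain $i_0,\dots,i_N$ which ends at a top or at a bad index. For $k<N$,
$$d(y_i,y_{i_k})\leq0.11\sum_{l<k}r_{i_l}\leq2.2\,r_{i_k},\qquad d(y_{i_k},x_{i_{k+1}})\leq0.1\,r_{i_k}+10b\,\ell_{i_{k+1}},$$
and $r_i\leq r_{i_k}\leq\ell_{i_{k+1}}/0.89$. So $10Q_i\subset B(x_j,3\ell_j)$ for every $j$ in the chain, and $h\geq\sum_ke_{i_k}$ in $10Q_i$. If $i_N$ is bad, this sum exceeds $\eta$ and we are done. If $i_N$ is a top, Lemma \ref{lemneigh} and \eqref{eqtop} give $d(z_i,z)\lesssim\sum_ke_{i_k}$.
\end{proof}

\subsection{The test function}

In this subsection all sums are over good indices. Put $f_i=t_z$ if $i$ is a top, and $f_i=t_i$ for the other good indices. On $10Q_i$ we have $0\leq f_i\leq\min(1,2r_i)$; for tops this uses \eqref{eqtop}. If $i$ is not a top, then $1/4\leq d_{z_i}\leq1$ on $10Q_i$. So \eqref{eqgrad}, \eqref{eqtop} and the last two lemmas give, for good $i$ and $j$,
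\begin{equation}\label{eqfi}
|\nabla f_i-\nabla t_z|\lesssim\min(1,h)\ \text{ in }10Q_i,\qquad|f_i-f_j|\lesssim r_i\min(1,h)\ \text{ in }10Q_i\cap10Q_j.
\end{equation}

Take smooth $\chi_i$ with $\one_{5Q_i}\leq\chi_i\leq1$, compact support in $10Q_i$, and $|\nabla\chi_i|\lesssim1/r_i$. Let $\phi_i=\chi_i/\max(1,\sum_j\chi_j)$. Then $|\nabla\phi_i|\lesssim1/r_i$ and $\sum_j\phi_j\leq1$, with equality on every good $5Q_i$. Since $\kappa(y_i,ar_i)<e_i^2$, by \eqref{eqtrunc} there are Lipschitz functions $\psi_i$ with values in $[0,1]$, equal to $1$ near $\bar B(y_i,ar_i)\setminus\Omega$, such that
\begin{equation}\label{eqpsi}
|\{\psi_i>0\}|+r_i^p\int|\nabla\psi_i|^p\lesssim e_i^2\,r_i^n.
\end{equation}
Define
$$w=\sum_i\phi_i\,f_i\,(1-\psi_i).$$
By \eqref{eqrl}, each term has compact support in $\Omega\cap10Q_i$. Its gradient is $\lesssim1+r_i|\nabla\psi_i|$. By bounded overlap, \eqref{eqsum} and \eqref{eqpsi}, the series converges in $W_0^{1,p}(\Omega)$. Clearly $0\leq w\leq1$.

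Let $Z$ be the union of the bad balls $5Q_j$ and of the sets $\{\psi_i>0\}$. By \eqref{eqsum} and \eqref{eqpsi},
$$\int_Z\Phi(|\nabla w-\nabla t_z|)\lesssim|Z|+\sum_ir_i^p\int|\nabla\psi_i|^p\lesssim\Gamma.$$
The set $\Omega\setminus Z$ is covered by the good balls $5Q_i$. Almost everywhere in $5Q_i\setminus Z$,
$$\nabla w-\nabla t_z=\sum_j\phi_j\,(\nabla f_j-\nabla t_z)+\sum_j(f_j-f_i)\,\nabla\phi_j,$$
which is $O(\min(1,h))$ by \eqref{eqfi}. Therefore
$$\int_{\Omega\setminus Z}\Phi(|\nabla w-\nabla t_z|)\lesssim\int h^2\lesssim\Gamma.$$
Lemma \ref{lemconv} now gives $D\lesssim\Gamma$. This completes the proof of Theorem \ref{thmA}.\qed

\section{Proof of Theorem \ref{thmB} and Corollary \ref{coro}}\label{secB}

\begin{proof}[Proof of Theorem \ref{thmB}]
The estimate \eqref{eqB0} is part (a) of the Main Lemma. Let $B=B(z,1)$, $t=t_z$ and $\gamma>D+|\Omega\triangle B|^2$, and let $w$ be given by part (b). We apply Maz'ya's truncation method \cite{Ma} to $V=(t-w)_+$. For $k\geq0$ put
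$$\tau_k=2^{-k},\qquad\sigma_k=(1-a)\tau_k/8,\qquad v_k=\min\big((V-\sigma_k)_+,\sigma_k\big).$$
In the ball $\{t>2\sigma_k\}$ we have $v_k=\sigma_k$ outside $\Omega$. Hence, a.e.\ in this ball,
$$|\nabla v_k|\leq|\nabla w-\nabla t|\,\one_{\Omega\cap\{\sigma_k<V<2\sigma_k\}}.$$
Also $\sum_kv_k\leq V$. By \eqref{eqmain},
\begin{equation}\label{eqmk}
\sum_km_k\lesssim\gamma,\qquad\text{where }m_k:=\int_{\{t>2\sigma_k\}}\big(\Phi(|\nabla v_k|)+v_k^2\big).
\end{equation}

The balls $\{t>2\sigma_k\}$ have radii in $[3/4,1]$, so they admit uniformly bounded Sobolev extension operators. For $p=2$ this gives $\sigma_k^2\capp(\{t\geq\tau_k/2\}\setminus\Omega)\lesssim m_k$. Summing over $k$, we obtain \eqref{eqB2}.

We turn to \eqref{eqB1}. In the ball $\{t>3\sigma_k\}$, let $\bar v_k$ be the mollification of $v_k$, in normal coordinates centered at $z$, at a scale equal to a small multiple of $\sigma_k$. Since $0\leq v_k\leq\sigma_k$, we have $|\nabla\bar v_k|\lesssim1$, and so $|\nabla\bar v_k|^2\lesssim\Phi(|\nabla\bar v_k|)$. By Jensen's inequality, the squared $W^{1,2}$ norm of $\bar v_k$ in that ball is $\lesssim m_k$. Let $\Sigma_k=\{3\sigma_k<t<3\tau_k\}$. The trace inequality on the spheres centered at $z$ (or the Sobolev inequality, if $k\leq2$) yields
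\begin{equation}\label{eqtrace}
\int_{\Sigma_k}\bar v_k^{\,q}\lesssim\tau_k\,m_k^{q/2}.
\end{equation}

Let $x$ lie on the radius ending at $\xi\in\partial B$, with $\tau_k/2<t(x)\leq\tau_k$. Put $Q=\bar B(x,at(x))$ and $T_k(\xi)=\Sigma_k\cap B(\xi,3\tau_k)$. The $\sigma_k$-neighborhood of $Q$ lies in $T_k(\xi)$. If $(v_k)_Q\leq\sigma_k/2$, then Lemma \ref{lemcap} gives $\kappa(x,at(x))\lesssim\tau_k^{-n}\int_{T_k(\xi)}\Phi(|\nabla v_k|)$. Otherwise $\tau_k^q\lesssim\tau_k^{-n}\int_{T_k(\xi)}\bar v_k^{\,q}$, and we use $\kappa\lesssim1$. Combining the two cases,
$$N_B(\xi)^q\lesssim\sum_k\bigg(\tau_k^{(2-n)q/2}\,m_k^{q/2-1}\int_{T_k(\xi)}\Phi(|\nabla v_k|)+\tau_k^{-n}\int_{T_k(\xi)}\bar v_k^{\,q}\bigg).$$
A given point belongs to $T_k(\xi)$ only for $\xi$ in a set of area $\lesssim\tau_k^{n-1}$. Since $(n-2)q/2\leq n-1$ and $q\geq2$, we conclude from \eqref{eqtrace} and \eqref{eqmk} that
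$$\int_{\partial B}N_B^{\,q}\lesssim\sum_km_k^{q/2}\lesssim\gamma^{q/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Apply \eqref{eqtrunc} with $p=p_2$. Since $(r|\nabla\psi|)^{p_1}\leq\one_{\{\psi>0\}}+(r|\nabla\psi|)^{p_2}$ a.e., we get $\kappa_{p_1}\lesssim\kappa_{p_2}$. The first claim follows from Theorem \ref{thmA}.

Assume \eqref{eqcdc}. For $r\leq R$, either $\bar B(x,r/2)\subset\Omega$ and $\kappa_{p_2}(x,r/2)=0$, or else $\kappa_{p_1}(x,r)\gtrsim c_0$. In both cases $\kappa_{p_2}(x,r/2)\lesssim c_0^{-1}\kappa_{p_1}(x,r)$. We conclude by using Theorem \ref{thmA} with $a=1/4$ for $p_2$ and with $a=1/2$ for $p_1$.

If $p_1>n$, then \eqref{eqcdc} holds by Morrey's inequality. If $\Omega\subset\R^2$ is simply connected, every circle centered at a point $x\notin\Omega$ meets $\R^2\setminus\Omega$. Then \eqref{eqcdc} follows from the one-dimensional Sobolev inequality on these circles.
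\end{proof}

\section{Proof of Theorem \ref{thmC}}

We return to the standard metrics. Let $v_i=|\Omega_i|$, and let $\bar\alpha(v)$ be the characteristic constant of a cap of volume $v$. As in \cite[Section 7]{FTV}, we split $\alpha_1+\alpha_2-2$ into the three nonnegative terms
$$\alpha_1-\bar\alpha(v_1),\qquad\alpha_2-\bar\alpha(v_2),\qquad T:=\bar\alpha(v_1)+\bar\alpha(v_2)-2.$$
Put $\mu=|\bS^n|-v_1-v_2$ and $h=\max_i|v_i-\frac12|\bS^n||$, so that $2h=\mu+|v_1-v_2|$. It is known that $T\gtrsim h^2$; see \cite[Corollary 12.4]{CS} and \cite[Section 7]{FTV}. On the sphere, $\ve_{2,\Omega_i}$ is bounded by a dimensional constant. So if $h\geq|\bS^n|/4$, both sides of the estimate in Theorem \ref{thmC} are comparable to $1$.

Suppose that $h<|\bS^n|/4$. The function $\bar\alpha$ is smooth, it equals $1$ at $|\bS^n|/2$, and $\bar\alpha'<0$ by Hadamard's formula. Hence $T=c_n\mu+O(h^2)$ with $c_n>0$. Together with $T\gtrsim h^2$, this gives
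$$T\approx\mu+h^2\approx\mu+(v_1-v_2)^2.$$
Since $\bar\alpha(v_i)\approx1$, Theorem \ref{thmA} yields
$$\min\big(1,\alpha_i-\bar\alpha(v_i)\big)\approx D_2(\Omega_i)\approx\int_{\Omega_i}\ve_{2,\Omega_i}^2.$$
Adding these estimates proves the theorem.\qed

\section{Counterexamples}\label{secex}

\subsection{The exponents in Theorem \ref{thmB}}

We work in $\R^n$. In both examples $s\to0$, and $B$ is the ball centered at $0$ with $|B|=|\Omega|$, so that $|\Omega\triangle B|\lesssim s^n$. The upper bounds for the deficit come from cutting off the eigenfunction of the unit ball near the hole.

Let $\Omega=B(0,1)\setminus\bar B((1-3s)e_1,s)$. Then $D_p(\Omega)\lesssim s^n$, and $N_B\gtrsim s$ on a cap of radius $\approx s$. So \eqref{eqB1} forces $2+2(n-1)/q\geq n$. Thus $q$ cannot be increased when $n\geq3$.

Let $p\leq n$ and $\Omega=B(0,1)\setminus\bar B(0,s)$. Put $k_s=s^{n-p}$ if $p<n$, and $k_s=|\log s|^{1-n}$ if $p=n$. Then $D_p(\Omega)\lesssim k_s\approx\kappa_p(0,aR)$, and $k_s\to0$. So the power $1/2$ in the definition of $N_B$ cannot be decreased.

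\subsection{The restriction on the volume}

We take $p=2$. On $\bS^n$, let $\Omega$ be the complement of $\bar B(o,s)\cup\Sigma$, where $\Sigma$ is a closed totally geodesic $(n-1)$-disc with center $o$ and radius $\sigma>s$. For fixed $\sigma$ and $s\to0$, we have $\lambda_2(B_0)\to0$, while $\lambda_2(\Omega)\geq\lambda_2(\bS^n\setminus\Sigma)>0$. So $D_2(\Omega)\to1$. On the other hand, the choice $B=\bS^n\setminus\bar B(o,s)$ shows that $\ve_{2,\Omega}(x)=0$ if $d(x,o)>\sigma/(1-a)$. Hence $\fint_\Omega\ve_{2,\Omega}^2\leq C(n,a)\sigma^n$. As $\sigma$ is arbitrarily small, the second inequality in \eqref{eqA} cannot hold uniformly in $\beta$.

In $\bH^n$, let $\Omega=B(o,R)\setminus\Sigma$, where $\Sigma=\partial B(o,R-1/2)$. The eigenvalue of $B(o,R)$ has a positive limit as $R\to\infty$, and $\Omega\supset B(o,R-1/2)$. So $D_2(\Omega)\to0$. Let $x\in\Omega$ be at distance less than $a/20$ from $\Sigma$, let $B\ni x$ be any ball, and put $r=\delta_B(x)$. The following bounds are uniform in $R$.
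\begin{itemize}
\item If $r\leq1/5$, then $B(x,2r)\subset B(o,R)$, so $|(\Omega\setminus B)\cap B(x,2r)|\gtrsim r^n$.
\item If $1/5<r\leq1$, then $B(x,ar)$ contains a cap of $\Sigma$ of radius $\approx a$, so $\kappa_2(x,ar)\gtrsim1$.
\item If $r>1$, then $B(x,r)\setminus\Omega$ contains a ball of radius $r/5$, so $|(B\setminus\Omega)\cap B(x,2r)|\gtrsim r^n$.
\end{itemize}
Thus $\ve_{2,\Omega}(x)\gtrsim1$. These points fill a fixed proportion of $\Omega$, so the first inequality in \eqref{eqA} cannot hold uniformly in $\beta$.

\begin{thebibliography}{AKN2}

\bibitem[AKN1]{AKN1} M. Allen, D. Kriventsov and R. Neumayer, \emph{Sharp quantitative Faber-Krahn inequalities and the Alt-Caffarelli-Friedman monotonicity formula}, Ars Inven. Anal. (2023), Paper No. 1.

\bibitem[AKN2]{AKN2} M. Allen, D. Kriventsov and R. Neumayer, \emph{Quantitative resolvent and eigenfunction stability for the Faber-Krahn inequality}, arXiv:2504.13053.

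\bibitem[Ba]{Ba} A. Baernstein II, \emph{Symmetrization in Analysis}, Cambridge University Press, 2019.

\bibitem[BDF]{BDF} V. B\"ogelein, F. Duzaar and N. Fusco, \emph{A quantitative isoperimetric inequality on the sphere}, Adv. Calc. Var. 10 (2017), 223--265.

\bibitem[BDS]{BDS} V. B\"ogelein, F. Duzaar and C. Scheven, \emph{A sharp quantitative isoperimetric inequality in hyperbolic $n$-space}, Calc. Var. Partial Differential Equations 54 (2015), 3967--4017.

\bibitem[Bo]{Bo} J. Boman, \emph{$L^p$-estimates for very strongly elliptic systems}, Report No. 29, Department of Mathematics, University of Stockholm, 1982.

\bibitem[BD]{BD} L. Brasco and G. De Philippis, \emph{Spectral inequalities in quantitative form}, in: Shape Optimization and Spectral Theory (A. Henrot, ed.), De Gruyter Open, 2017.

\bibitem[BDV]{BDV} L. Brasco, G. De Philippis and B. Velichkov, \emph{Faber-Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015), 1777--1831.

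\bibitem[CS]{CS} L. Caffarelli and S. Salsa, \emph{A Geometric Approach to Free Boundary Problems}, American Mathematical Society, 2005.

\bibitem[CET]{CET} E. Casey, M. Engelstein and T. Toro, \emph{Characterizing higher-dimensional H\"older domains via spherical geometric functions}, arXiv:2610.13866.

\bibitem[FTV]{FTV} I. Fleschler, X. Tolsa and M. Villa, \emph{Faber-Krahn inequalities, the Alt-Caffarelli-Friedman formula, and Carleson's $\ve^2$ conjecture in higher dimensions}, arXiv:2306.06187.

\bibitem[FH]{FH} S. Friedland and W. K. Hayman, \emph{Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions}, Comment. Math. Helv. 51 (1976), 133--161.

\bibitem[FJ]{FJ} N. Fusco and V. Julin, \emph{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations 50 (2014), 925--937.

\bibitem[FMP]{FMP} N. Fusco, F. Maggi and A. Pratelli, \emph{The sharp quantitative isoperimetric inequality}, Ann. of Math. 168 (2008), 941--980.

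\bibitem[FZ]{FZ} N. Fusco and Y. R.-Y. Zhang, \emph{A quantitative form of the Faber-Krahn inequality}, Calc. Var. Partial Differential Equations 56 (2017), Paper No. 138.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem[GMR]{GMR} A. Guerra, J. M. Machado and J. P. G. Ramos, \emph{On the effective sharp stability of the Faber-Krahn inequality}, arXiv:2609.07772.

\bibitem[J]{J} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990), 1--15.

\bibitem[Ma]{Ma} V. Maz'ya, \emph{Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, 2nd ed., Springer, 2011.

\end{thebibliography}

\end{document}
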